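\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Mode}{\operatorname{Mod}^\pm}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\Norm}{\operatorname{Norm}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vC}{\mathcal{C}}
\newcommand{\vM}{\mathcal{M}}
\newcommand{\vQ}{\mathcal{Q}}
\newcommand{\vR}{\mathcal{R}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\hd}{\hat d}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Coarse rigidity of normal subgroups in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brendle--Margalit and McLeay showed that normal subgroups of the extended mapping class group whose minimal supports are small have no unexpected automorphisms. We prove that all of these groups are coarsely rigid. Every quasi-isometry of such a group (every coarse equivalence, if it is not finitely generated) is close to conjugation by a mapping class, and every group with the same coarse geometry is virtually isomorphic to it. The same holds for most surface braid groups. For subgroups containing a fixed power of every Dehn twist we prove more: every coarse embedding into a mapping class group of the same complexity is induced by a homeomorphism. In particular, the mapping class group admits no proper coarse embedding into itself. Both results come from a theorem about Lipschitz, bounded-to-one maps defined on products of trees.
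\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be a connected oriented surface of genus $g$ with $n$ punctures. For subsurfaces we add a superscript, so that $\Sigma_{g,n}^b$ has $b$ boundary components and \emph{complexity} $\xi=3g-3+n+b$. The isotopy classes of homeomorphisms of $\Sigma$ form the \emph{extended mapping class group} $\Mode(\Sigma)$, and those that preserve orientation form the \emph{mapping class group} $\Mod(\Sigma)$.

A normal subgroup $N$ of $\Mode(\Sigma)$ is \emph{geometric} when conjugation identifies $\Mode(\Sigma)$ with $\Aut N$. The first example was $\Mod(\Sigma)$, by Ivanov \cite{Iv97} and Korkmaz \cite{Kor}. The Torelli group and the Johnson kernel followed \cite{FI,BM04,Kida}. Brendle--Margalit \cite{BM} then proved that on a closed surface a single element of small support is enough, and McLeay \cite{McL} extended their theorem to punctured surfaces. They also computed the abstract commensurator $\Comm N$. Thus the surface can be recovered from the group law of $N$.

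For $N=\Mod(\Sigma)$ the group law is not needed. Hamenst\"adt \cite{Ham} and Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} recover the surface from the large-scale geometry of the group. We show that this can be done for every normal subgroup in the theorems of Brendle--Margalit and McLeay.

\subsection{Main theorem on normal subgroups}

Many of these subgroups are not finitely generated, so we use the coarse geometry of countable groups.

\subsection*{Coarse equivalences}
A map $\phi:A\to B$ between countable groups is \emph{coarse} if, for each $s\in A$, the expression $\phi(x)^{-1}\phi(xs)$ takes finitely many values. Two maps $\phi,\phi'$ are \emph{close} if $\phi(x)^{-1}\phi'(x)$ takes finitely many values. A coarse map is a \emph{coarse embedding} if each value of $\phi(x)^{-1}\phi(y)$ arises from finitely many values of $x^{-1}y$. It is a \emph{coarse equivalence} if it has a coarse inverse up to closeness. Between finitely generated groups the coarse equivalences are exactly the quasi-isometries. We therefore write $\QI(A)$ for the group of closeness classes of coarse equivalences $A\to A$.

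\subsection*{Small blocks}
In this paper a \emph{region} is an isotopy class of connected essential subsurfaces of complexity at least one. The \emph{curves of} a region are its essential non-peripheral simple closed curves. A region $U$ is \emph{active} for $N$ if some element of $N$ preserves $U$ and moves a curve of $U$. By Lemma \ref{active}, the element can be taken to be supported in $U$.

A \emph{block} is an active region with exactly one boundary component. It is \emph{minimal} if it contains no other block. Write $g(Q)$ and $n(Q)$ for the genus and the number of punctures of $Q$. A block $Q$ is \emph{small} if there are blocks $Q_1,Q_2$ with
\begin{align}
g&\ge g(Q)+\max\{g(Q_1)+g(Q_2),2\}+1,\label{s1}\\
n&\ge n(Q)+\max\{n(Q_1)+n(Q_2),1\}+1.\label{s2}
\end{align}
Condition \eqref{s1} is dropped when $g=0$, and \eqref{s2} is dropped when $n=0$. This is McLeay's notion of small support \cite{McL}, stated for subsurfaces. As in \cite{BM}, a twist about the boundary of a subsurface does not make that subsurface a support.

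\begin{main}\label{rigid}
Let $N$ be a normal subgroup of $\Mode(\Sigma)$ that has a block, and suppose that every minimal block is small. Then the natural homomorphisms
\[
\Mode(\Sigma)\to\Aut N\to\Comm N\to\QI(N)
\]
are isomorphisms. Moreover, every countable group coarsely equivalent to $N$ admits a homomorphism to $\Mode(\Sigma)$ with finite kernel and with image commensurable with $N$.
\end{main}

The first two isomorphisms are due to Brendle--Margalit \cite[Theorem 1.1]{BM} and McLeay \cite[Theorem 1]{McL}. We call $N$ \emph{coarsely rigid} if $\Mode(\Sigma)\to\QI(N)$ is an isomorphism and the last sentence of the theorem holds.

On a closed surface the hypothesis says only that $N$ has a block of genus less than $g/3$. It holds for the normal closure of any partial pseudo-Anosov element supported in such a subsurface. In large genus it holds for the derived and lower central series of the Torelli group, for the Magnus filtration, and for the kernels of the quantum representations \cite[Section 1.1]{BM}. We assume nothing about finiteness properties or distortion, and $N$ is not required to contain a multitwist. The theorem also gives a complete coarse classification of these groups.

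\begin{cor}\label{classify}
Two subgroups $N,N'$ of $\Mode(\Sigma)$ as in Theorem \ref{rigid} are coarsely equivalent if and only if $N\cap N'$ has finite index in both.
\end{cor}

\subsection*{The Johnson filtration}
The terms of the Johnson filtration are the kernels of the outer actions of $\Mod(\Sigma)$ on the lower central quotients of $\pi_1(\Sigma)$. Their minimal blocks are the subsurfaces homeomorphic to $\Sigma^1_{2,0}$, $\Sigma^1_{1,1}$ or $\Sigma^1_{0,3}$. These are small in the following ranges, see \cite[Section 1.1]{BM} and \cite[Section 6.3]{McL}.

\begin{cor}
If $g\ge7$ and $n=0$, or if $g,n\ge5$, then every term of the Johnson filtration is coarsely rigid.
\end{cor}

\subsection*{Surface braid groups}
Let $\mathcal B_{g,n}$ be the kernel of the forgetful map $\Mod(\Sigma_{g,n})\to\Mod(\Sigma_{g,0})$. One can push a disc containing all the punctures around the surface, so $\Sigma^1_{g,0}$ is a minimal block, and it is not small. A short additional argument deals with this block.

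\begin{thm}\label{braid}
If $g\ge4$ and $n\ge7$ then $\mathcal B_{g,n}$ is coarsely rigid.
\end{thm}

\subsection*{The size of the support}
Some hypothesis is needed in Theorem \ref{rigid}, since there are free normal subgroups \cite{DGO}. Brendle--Margalit and McLeay conjecture that their theorems hold whenever the supports occupy less than half of the surface. We do not reach that range. Our construction of an action of $\QI(N)$ on a complex of regions needs only two disjoint active regions. Smallness is used afterwards, to find a component of the complex whose automorphism group is known.

\subsection{Main theorem on coarse embeddings}

Bowditch \cite{Bow18} proved that a quasi-isometric embedding of $\Mod(\Sigma)$ into itself is close to a left multiplication. A coarse embedding may distort distances arbitrarily. For example, every injective homomorphism is a coarse embedding. Our second theorem shows that rigidity holds for these maps too.

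\begin{main}\label{embed}
Let $\xi(\Sigma)=\xi(\Sigma')\ge4$. Let $H$ be a subgroup of $\Mod(\Sigma)$ that contains the $m$th power of every Dehn twist, for some $m\ge1$. Then every coarse embedding $H\to\Mod(\Sigma')$ is close to the map $x\mapsto\theta x\theta^{-1}$ for a homeomorphism $\theta:\Sigma\to\Sigma'$.
\end{main}

In particular, every coarse embedding of $\Mod(\Sigma)$ into itself is a quasi-isometry. To our knowledge this case is already new. Embeddings in the measured setting are studied by Gurieva \cite{Gur}.

\subsection{Main theorem on products of trees}

Normal subgroups can be badly distorted \cite{BFP}, so the quasiflats used in \cite{BKMM} are not available. We use products of free groups instead.

The \emph{rank} $k$ of $N$ is the largest number of pairwise disjoint active regions. Let $T$ be the vertex set of the $4$-valent tree, with a root $o$. We give $T^k$ the $\ell^1$ metric $\rho$ and also write $o$ for $(o,\dots,o)$. Let $E\subset N$ be finite. A map $\beta:T^k\to N$ is \emph{$E$-regular} if its fibres have at most $|E|$ points and $\beta(a)^{-1}\beta(b)\in E$ whenever $a$ and $b$ are adjacent. Below, $d_W$ denotes the distance between subsurface projections to $W$.

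\begin{main}\label{trees}
Let $\xi(\Sigma)\ge2$, let $N$ be an infinite normal subgroup of $\Mod(\Sigma)$ of rank $k$, and let $E\subset N$ be finite. There is a constant $C$ with the following property. Let $\beta_0,\dots,\beta_k:T^k\to N$ be $E$-regular, and suppose that for each $i\ge1$ the maps $\beta_0$ and $\beta_i$ are close on the $i$th coordinate axis. Then every active region $W$ satisfies
\[
\min_{1\le i\le k}d_W\big(\beta_0(o),\beta_i(o)\big)\le C.
\]
\end{main}

The constant does not depend on the distance between the axes. This uniformity is what allows us to control whole centralisers.

The closest earlier work is that of Hagen--Sisto \cite{HS}. They use the largest number of factors in a coarsely embedded product of trees to distinguish mapping class groups, Torelli groups, Johnson kernels and surface braid groups from one another. Exponential growth was used to control coarse embeddings of products by Hume--Sisto \cite{HuS} and Bensaid \cite{Ben}. The idea of deducing rigidity from products of trees in asymptotic cones is taken from Bowditch \cite{Bow18,Bow20}, and we use his theorem on such products. The local-to-global argument in Lemma \ref{diagonal} is modelled on the higher rank Morse lemma of Kapovich--Leeb--Porti \cite{KLP}.

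\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects background and defines a pseudometric that sees only the active regions. In Section \ref{sec:growth} we show that nearly all long words in $N$ are long in this pseudometric. Section \ref{sec:trees} uses this to prove Theorem \ref{trees}. In Section \ref{sec:complex} we obtain an action of $\QI(N)$ on a complex of regions. Theorem \ref{rigid} and its applications are proved in Section \ref{sec:rigid}, and Theorem \ref{embed} in Section \ref{sec:embed}.

\section{Preliminary results}\label{sec:prelim}

Throughout, $G=\Mod(\Sigma)$ with $\xi=\xi(\Sigma)\ge2$, and $N$ is an infinite normal subgroup of $G$ of rank $k$. All constants may depend on $\Sigma$ and $N$. For a region $U$ we write $N_U$ for the group of elements of $N$ supported in $U$.

\subsection{Active regions}

\begin{lem}\label{active}
If $U$ is active then $N_U$ contains a free group of rank two whose nontrivial elements are pseudo-Anosov on $U$. In particular, every region containing $U$ is active.
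\end{lem}

\begin{proof}
Suppose that $f\in N$ preserves $U$ and moves a curve $c$ of $U$. The commutator of $f$ with the twist about $c$ is a product of opposite twists about $f(c)$ and $c$. It lies in $N_U$ and acts on the curves of $U$ with infinite order. So $N_U$ maps onto an infinite normal subgroup of the pure mapping class group of the interior of $U$. Such a subgroup contains a free, purely pseudo-Anosov group of rank two \cite{Iv92}, and a free group lifts.
\end{proof}

\subsection{Subsurface projections}

Fix a word metric $d$ on $G$ and a complete clean marking $\mu$ of $\Sigma$. For a region $W$ and $x\in G$, let $\pi_W(x)$ be the projection of $x\mu$ to the curve graph $\vC(W)$. Let $d_W(x,y)$ be the diameter of $\pi_W(x)\cup\pi_W(y)$, so that $d_{fW}(fx,fy)=d_W(x,y)$. Two regions \emph{overlap} if they are neither disjoint nor nested. By Masur--Minsky \cite{MM1,MM2} and Behrstock \cite{Beh} there is a constant $M$ such that the following hold.
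\begin{enumerate}
\item[(S1)] Each $\vC(W)$ is $M$-hyperbolic, and $d_W(x,y)\le M(d(x,y)+1)$.
\item[(S2)] For fixed $x,y$, only finitely many regions satisfy $d_W(x,y)>M$.
\item[(S3)] If $V,W$ overlap then $\min\{d_V(x,\partial W),d_W(x,\partial V)\}\le M$.
\item[(S4)] If $\partial W$ cuts $V$ and $d_W(x,y)>2M$, then every geodesic from $\pi_V(x)$ to $\pi_V(y)$ passes within $M$ of $\pi_V(\partial W)$.
\end{enumerate}
We use Gromov products and cross ratios:
\begin{align*}
(x|y)^W_p&=\tfrac12\big(d_W(p,x)+d_W(p,y)-d_W(x,y)\big),\\
[x,x';y,y']_W&=d_W(x,y)+d_W(x',y')-d_W(x,y')-d_W(x',y).
\end{align*}

\subsection*{Separation}
We say that $V$ \emph{separates} $A\subset G$ from $B\subset G$ if every geodesic in $\vC(V)$ with endpoints in $\pi_V(A)$ is at distance at least $K_0$ from every geodesic with endpoints in $\pi_V(B)$. The constant $K_0$ is fixed by the next lemma.

\begin{lem}\label{block}
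There are constants $K_0$ and $M_1$ with the following properties. Suppose that $V$ separates $\{x,x'\}$ from $\{y,y'\}$.
\begin{enumerate}
\item If $W$ is a region that is not disjoint from $V$, then $|[x,x';y,y']_W|\le M_1$.
\item If $W$ separates $\{x,y'\}$ from $\{x',y\}$, then $W$ is disjoint from $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $K_0$ large compared with $M$. The bounds obtained for (1) will depend only on $M$. If $W=V$, then (1) is the four point condition for hyperbolicity. Otherwise the boundary of one region cuts the other.

Suppose that $\partial W$ cuts $V$. Then $\pi_V(\partial W)$ is far from one of the two geodesics. By (S4) one of $d_W(x,x')$ and $d_W(y,y')$ is at most $2M$, so the cross ratio is at most $4M$ in absolute value.

Suppose that $\partial V$ cuts $W$. For $p\in\{x,x'\}$ and $q\in\{y,y'\}$ we have $d_V(p,q)>2M$. By (S4), $d_W(p,q)$ equals $d_W(p,\partial V)+d_W(\partial V,q)$ up to bounded error. These terms cancel in the cross ratio. This proves (1).

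In (2), hyperbolicity shows that $[x,x';y,y']_W$ is at least $2K_0$ minus a constant depending on $M$. This exceeds $M_1$ when $K_0$ is large, so (1) applies.
\end{proof}

\subsection{Asymptotic cones}

The active regions form a $G$-invariant family that is closed under enlargement. They are therefore the witnesses of a hierarchically hyperbolic graph of multicurves \cite{Vok}, \cite[Section 2.3]{RV}. Pulling back its metric by an orbit map gives a left-invariant pseudometric $\hd$ on $G$ that is bounded by a multiple of $d$. Write $[t]_K=t$ if $t\ge K$ and $[t]_K=0$ otherwise. For every sufficiently large $K$ there is a distance formula
\begin{equation}\label{df}
\hd(x,y)\asymp\sum_{W\text{ active}}[d_W(x,y)]_K,
\end{equation}
with additive and multiplicative errors depending on $K$.

There is also a coarse median $m:G^3\to G$ of finite rank for $\hd$ \cite[Section 7]{BHS}. For each active $W$, the projection of $m(x,y,z)$ is uniformly close to the centre of the triangle spanned by the projections of $x,y,z$. The map $m$ is coarsely Lipschitz and satisfies the median identities up to bounded error.

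Fix a non-principal ultrafilter and scales $\lambda_\nu\to\infty$. By the \emph{cone} we mean the set of all sequences in $G$, with distance $\lim\hd(x_\nu,y_\nu)/\lambda_\nu\in[0,\infty]$, modulo distance zero. We usually omit the index $\nu$. The cone is a median algebra under the limit of $m$. The points at finite distance from a given point form a convex subset, which is an asymptotic cone in the usual sense. It is bilipschitz equivalent to a complete median metric space with the same median \cite[Section 6]{Bow18}.

Recall that the \emph{gate} of a point $x$ in a median interval $[u_0,u_1]$ is $x^*=m(x,u_0,u_1)$. It satisfies $m(x,u,v)=m(x^*,u,v)$ for all $u,v$ in the interval.

\begin{lem}\label{separate}
Let $u\ne v$ be points of the cone at finite distance. Let $A,B$ be finite sets of sequences such that, in the cone, $m(u,v,a)=u$ for $a\in A$ and $m(u,v,b)=v$ for $b\in B$. Then, for almost every index, some active region separates $A$ from $B$.
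\end{lem}

\begin{proof}
Choose sequences representing $u$ and $v$. For active $V$, let $e_V$ be the largest of the numbers $d_V(u,m(u,v,a))$ and $d_V(v,m(u,v,b))$. Fix a large $K$. By \eqref{df}, the sum $\sum_V[e_V]_K$ is $o(\lambda)$, while $\sum_V[d_V(u,v)]_{4K}$ is comparable to $\lambda$. So for almost every index some $V$ satisfies $d_V(u,v)\ge4K$ and $e_V\le d_V(u,v)/4$.

Consider a geodesic from $\pi_V(u)$ to $\pi_V(v)$. Up to bounded error, the nearest points to $\pi_V(A)$ lie in its first quarter and the nearest points to $\pi_V(B)$ lie in its last quarter. If $K$ is large then $V$ separates $A$ from $B$.
\end{proof}

It follows that the cone has median rank at most $k$. Indeed, suppose that it contains a median cube $\{0,1\}^{k+1}$. Lemma \ref{separate} gives an active region for each pair of opposite faces. By Lemma \ref{block}(2) these $k+1$ regions are pairwise disjoint, which is impossible. We can therefore apply the following result \cite[Section 4]{Bow18}.

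\begin{thm}[Bowditch]\label{furry}
Consider a direct product of $k$ real trees in which every point has valence at least three. Any continuous injection with closed image from this product to a complete median metric space of rank at most $k$ is a median homomorphism with convex image.
\end{thm}

\section{Growth in normal subgroups}\label{sec:growth}

Fix a finite set $E\subset N$ containing the identity, and let $E^r$ be the set of products of $r$ elements of $E$. The goal of this section is to show that few elements of $E^r$ are short for $\hd$.

\begin{prop}\label{growth}
There are $c>0$ and $C_0$ such that, for all $r$,
\[
\#\{h\in E^r:\hd(1,h)\le cr\}\le C_0\,2^{r/4}.
\]
\end{prop}

The pseudometric $\hd$ ignores inactive regions and annuli. We first show that a path in $N$ makes little progress in inactive regions. We then show that progress in annuli accounts for few elements.

\subsection{Inactive regions}

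\begin{lem}\label{inactive}
For each $\eta>0$ there is $K$ such that every $h\in E^r$ satisfies
\[
\sum_{U\text{ inactive}}[d_U(1,h)]_K\le\eta r.
\]
\end{lem}

\begin{proof}
Let $x_0,\dots,x_r$ be a path in $N$ with $x_j^{-1}x_{j+1}\in E$. By (S1) there is $L$ such that $d_U(x_j,x_{j+1})\le L$ for all $U$. We claim that for each $\epsilon>0$ there is $C_\epsilon$ such that
\begin{equation}\label{sublinear}
d_U(x_0,x_r)\le\epsilon r+C_\epsilon
\end{equation}
for every such path and every inactive $U$.

Choose an integer $l\ge M/\epsilon$. Let $\mathcal U$ be the set of regions $U'$ with $d_{U'}(1,h)>M$ for some $h\in E^l$. It is finite by (S2). We move along the path by the following rule. If $x_j^{-1}U\notin\mathcal U$, we advance $l$ steps, stopping early if the path ends. This changes the projection to $U$ by at most $M$. If $x_j^{-1}U\in\mathcal U$, we jump to the last index $j'$ with $x_{j'}^{-1}U=x_j^{-1}U$ and then take one step, if possible. The element $x_{j'}x_j^{-1}\in N$ preserves the inactive region $U$, so the jump does not change the projection. There are at most $|\mathcal U|$ jumps. Hence $d_U(x_0,x_r)\le M(r/l+2)+L|\mathcal U|$, which proves the claim.

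Now take a path from $1$ to $h$, and let $U$ be inactive with $d_U(1,h)>4M$. Let $s$ be the last index with $d_U(1,x_s)\le2M$, and let $t$ be the first later index with $d_U(x_t,h)\le2M$. Put $I_U=\{s+1,\dots,t-1\}$. Applying \eqref{sublinear} between $x_s$ and $x_t$ gives
\[
d_U(1,h)\le\epsilon|I_U|+C',\qquad C'=4M+\epsilon+C_\epsilon.
\]
For $K=2C'$ we obtain $[d_U(1,h)]_K\le2\epsilon|I_U|$.

If $j\in I_U$, then the points $1,x_j,h$ are pairwise more than $2M$ apart in $U$. This cannot happen for two overlapping regions, because two of the three points would satisfy the same alternative in (S3). A family of pairwise non-overlapping regions has at most $\xi^2$ members, since its members of a given complexity are disjoint. So $\sum|I_U|\le\xi^2r$. Take $\epsilon=\eta/(2\xi^2)$.
\end{proof}

\subsection{Counting with hierarchies}

We use the following facts about a hierarchy joining $\mu$ to $h\mu$ \cite[Sections 4--6]{MM2}. It is a collection of geodesics in curve graphs of regions and annuli, with at most one for each domain. The geodesic with domain $U$ has length $d_U(1,h)$ up to bounded error, and the total length is linearly bounded by $d(1,h)$. Each domain other than $\Sigma$ is one of boundedly many component domains of a vertex on a geodesic whose domain has larger complexity.

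A resolution of the hierarchy gives a sequence of complete clean markings from $\mu$ to $h\mu$, with consecutive terms a bounded distance apart. Each step uses a different edge of the hierarchy. The base pants decomposition changes only when that edge belongs to a non-annular geodesic.

\begin{proof}[Proof of Proposition \ref{growth}]
Let $h\in E^r$ and choose a hierarchy from $\mu$ to $h\mu$. For $j\ge1$, let $s_j$ be the total number of vertices on geodesics whose domains are regions of complexity at least $j$. Then $s_{\xi+1}=0$, and the number of domains of complexity $j$ is bounded by a multiple of $s_{j+1}+1$.

Given $\eta$, take $K$ large enough for Lemma \ref{inactive} and for \eqref{df}. Bound each distance by $d_U\le[d_U]_K+K$. Applying the lemma to the inactive domains and \eqref{df} to the active ones gives
\[
s_j\le\eta r+C_\eta\big(\hd(1,h)+s_{j+1}+1\big).
\]
This holds for every $\eta>0$. By downward induction on $j$, for every $\eta>0$ there is $C'_\eta$ with $s_1\le\eta r/2+C'_\eta(\hd(1,h)+1)$. So there is $c=c(\eta)>0$ such that $s_1+1\le\eta r$ whenever $\hd(1,h)\le cr$ and $r$ is large.

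For such $h$, cut a resolution into maximal runs with constant base. There are $u\le\eta r$ runs. Their lengths $b_1,\dots,b_u$ satisfy $\sum b_i\le Ar$ for a constant $A\ge4$ that is independent of $\eta$. A marking with a given base is determined, up to boundedly many choices, by $\xi$ twisting numbers. After increasing $A$, there are thus at most $Ab_i^\xi$ choices for the last marking of the $i$th run, once the last marking of the previous run is known. The number of possibilities for $h\mu$ is at most
\[
\sum_{u\le\eta r}\ \sum_{b_1+\dots+b_u\le Ar}\ \prod_iAb_i^\xi\ \le\ 2^{r/8}\sum_{u\le\eta r}Z^u,
\qquad Z=\sum_{b\ge1}Ab^\xi2^{-b/(8A)}.
\]
Choose $\eta$ so that $Z^\eta\le2^{1/8}$. The stabiliser of $\mu$ is finite, and the proposition follows.
\end{proof}

\section{Products of trees}\label{sec:trees}

In this section we prove Theorem \ref{trees}. We first pass to sparse subtrees on which the maps become bilipschitz in the cone. We then show that the image of a diagonal line passes near the image of the root in every active curve graph. Finally we compare the maps $\beta_i$ at a very large scale. We may assume that $1\in E$, and we take $c$ and $C_0$ from Proposition \ref{growth}.

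\subsection{Sparse subtrees}

Fix a subtree $\Theta\subset T$ in which the root has three children, each vertex whose depth is a positive square has two children, and every other vertex has one child. Write $|a|=\rho(o,a)$. We call a map $\gamma:\Theta^k\to N$ \emph{good} if $\gamma(a)^{-1}\gamma(b)\in E$ for adjacent $a,b$, and
\[
\hd(\gamma(a),\gamma(b))\ge c\,\rho(a,b)\quad\text{whenever}\quad\rho(a,b)\ge\max\{r_0,(|a|+|b|)^{2/3}\}.
\]
The constant $r_0$ depends only on $E$ and is chosen in the next proof.

\begin{lem}\label{random}
Given $E$-regular maps $\beta_0,\dots,\beta_k$, there is a product $\iota=\iota_1\times\dots\times\iota_k$ of root-preserving automorphisms of $T$ such that every $\beta_i\circ\iota$ is good on $\Theta^k$.
\end{lem}

\begin{proof}
Choose the $\iota_j$ independently with respect to Haar measure. Let $a,b\in\Theta^k$ and $r=\rho(a,b)$. Let $e_j$ be the distance from $b_j$ to the segment $[o,a_j]$. After exchanging $a$ and $b$ if necessary, $\sum e_j\ge r/2$. Conditioned on $\iota(a)$, the point $\iota(b)$ is then uniformly distributed on a set of at least $2^{r/2}$ points, all at distance $r$ from $\iota(a)$. By Proposition \ref{growth}, any $E$-regular map $\beta$ satisfies
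\[
\mathbb P\big[\hd(\beta\iota(a),\beta\iota(b))\le cr\big]\le C_0|E|\,2^{-r/4}.
\]
The tree $\Theta$ has at most $1+3t\,2^{\sqrt t}$ vertices of depth at most $t$. So the number of pairs with $(|a|+|b|)^{2/3}\le r$ is $2^{O(r^{3/4})}$. The series $\sum_r2^{O(r^{3/4})}2^{-r/4}$ converges. If $r_0$ is large, the probability that $\beta\circ\iota$ is not good is therefore less than $1/(k+1)$.
\end{proof}

\begin{lem}\label{limit}
Any sequence of good maps, rescaled by $\lambda_\nu\to\infty$, converges to a median embedding of $\Theta_\infty^k$ in the cone with convex image. Here $\Theta_\infty$ is the asymptotic cone of $\Theta$ based at the root. The embedding is bilipschitz, with lower constant $c$.
\end{lem}

\begin{proof}
The limit is bilipschitz because $\lambda^{2/3}=o(\lambda)$. Its image is closed because $\Theta_\infty$ is complete. The tree $\Theta$ has no leaves, and every vertex of depth $O(\lambda)$ is within $O(\sqrt\lambda)$ of a branch point. So every point of $\Theta_\infty$ has valence at least three, and Theorem \ref{furry} applies.
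\end{proof}

\subsection{Diagonal lines}

Let $\gamma$ be good and let $\ell:\ZZ\to\Theta$ be a geodesic with $\ell(0)=o$. Given an integer $\tau\ge1$, put
\[
t_{\pm j}=\pm(2^j-1)\tau\quad(j\ge0),\qquad y_j=\gamma\big(\ell(t_j),\dots,\ell(t_j)\big)\quad(j\in\ZZ).
\]

\begin{lem}\label{diagonal}
There are $\tau$ and $C_1$, depending only on $E$, such that $(y_{-J}|y_J)^W_{y_0}\le C_1$ for all $\gamma$ and $\ell$, all $J\ge1$, and all active $W$.
\end{lem}

\begin{proof}
Put $\Delta_j=t_{j+1}-t_j$. Consecutive gaps have ratio between $1/2$ and $2$, and $|t_j|\le2\Delta_j$. Say that $x\in G$ is \emph{$\epsilon$-behind} $j$ if
\[
\hd\big(y_j,m(x,y_j,y_{j+1})\big)\le\epsilon\Delta_j.
\]

\emph{Claim 1.} Fix $0<\epsilon\le c/2$. If $\tau$ is large enough, then any $x$ that is $\epsilon$-behind $j$ is $\epsilon$-behind $j+1$.

Otherwise, take counterexamples with $\tau\to\infty$ and rescale by $\Delta_j$. Let $u_0,u_1,u_2$ be the limits of $y_j,y_{j+1},y_{j+2}$. Lemma \ref{limit} identifies the interval $[u_0,u_2]$ with a box $[0,s]^k$, where $s>1$ and $u_1=(1,\dots,1)$. Let $x^*=(x_1,\dots,x_k)$ be the gate of $x$ in this box. The point $m(x,u_0,u_1)$ has coordinates $\min\{x_i,1\}$, and it lies within $c/2$ of $u_0$. So every $x_i$ is at most $1/2$. Then $m(x,u_1,u_2)=m(x^*,u_1,u_2)=u_1$. This contradicts the assumption that $x$ is not $\epsilon$-behind $j+1$.

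\emph{Claim 2.} If $\tau$ is large enough, then for all $\gamma,\ell,J$ there are $k$ pairwise disjoint active regions, each separating $\{y_{-J},y_0\}$ from $\{y_1,y_J\}$.

Otherwise, take counterexamples with $\tau\to\infty$ and rescale by $\tau$. For fixed $\epsilon$ and large $\tau$, the point $y_{-J}$ is $\epsilon$-behind $-J$. By Claim 1 it is $\epsilon$-behind $0$. So in the cone its gate in $[y_0,y_1]$ is $y_0$. The same argument for the reversed line shows that the gate of $y_J$ is $y_1$.

The interval $[y_0,y_1]$ is a cube $[0,1]^k$. For each $i$, apply Lemma \ref{separate} to the edge at $y_0$ in direction $i$. Take $A$ to consist of $y_{-J}$ and the corners with $i$th coordinate $0$. Take $B$ to consist of $y_J$ and the other corners. The resulting $k$ regions are pairwise disjoint by Lemma \ref{block}(2). This contradicts the choice of counterexamples.

Fix $\tau$ as in Claim 2. Since $N$ has rank $k$, an active region $W$ cannot be disjoint from all $k$ regions. Lemma \ref{block}(1) gives $[y_{-J},y_0;y_J,y_1]_W\ge-M_1$. By the triangle inequality,
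\[
(y_{-J}|y_J)^W_{y_0}\le d_W(y_0,y_1)+M_1/2.
\]
The right side is bounded by (S1), since $y_0^{-1}y_1\in E^{k\tau}$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{trees}]
Let $\gamma_i=\beta_i\circ\iota$ be the good maps from Lemma \ref{random}. Since $\iota$ preserves the axes, $\gamma_0$ and $\gamma_i$ are close on the $i$th axis. Put $p=\gamma_0(o)$ and $q_i=\gamma_i(o)$.

Choose rays $\ell_1,\ell_2,\ell_3$ from the root of $\Theta$ with distinct first edges. Let $t=t_J$, with $\tau$ as in Lemma \ref{diagonal}. The \emph{grid points} are the elements $\gamma_0(\ell_{a_1}(t),\dots,\ell_{a_k}(t))$ with $a_i\in\{1,2,3\}$. For $a\in\{1,2,3\}$ put
\[
z^a=\gamma_0\big(\ell_a(t),\dots,\ell_a(t)\big),\qquad w_i^a=\gamma_i\big(\ell_a(t),\dots,\ell_a(t)\big).
\]
Let $B_{i,a}$ consist of $w_i^a$ and the grid points with $a_i=a$. Let $A_{i,a}$ consist of $p$, $q_i$, and the other grid points.

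Let $J\to\infty$ and rescale by $t$. The points $p$ and $q_i$ have the same limit $u$. The point $\ell_a(t)$ on the $i$th axis has the same limit $v\ne u$ under $\gamma_0$ and under $\gamma_i$. Applying Lemma \ref{limit} to both maps, we see that $m(u,v,\cdot)$ equals $u$ on $A_{i,a}$ and equals $v$ on $B_{i,a}$. By Lemma \ref{separate} we can fix $J$ so that, for all $i$ and $a$, an active region $V_{i,a}$ separates $A_{i,a}$ from $B_{i,a}$. For $i\ne j$, Lemma \ref{block}(2) applied to four grid points shows that $V_{i,a}$ and $V_{j,b}$ are disjoint.

Let $W$ be active. There is an index $i$ such that none of $V_{i,1},V_{i,2},V_{i,3}$ is disjoint from $W$. Otherwise we could choose one region for each index and obtain $k+1$ pairwise disjoint active regions. Write $q=q_i$ and $w^a=w^a_i$. For each $a$, Lemma \ref{block}(1) gives
\[
d_W(p,q)=(q|z^a)^W_p+(p|w^a)^W_q+\tfrac12[p,q;w^a,z^a]_W\le(q|z^a)^W_p+(p|w^a)^W_q+M_1/2.
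\]
By Lemma \ref{diagonal}, we have $(z^a|z^b)^W_p\le C_1$ for $a\ne b$. Hyperbolicity then gives a constant $C_2$ such that $(q|z^a)^W_p>C_2$ for at most one $a$. In the same way, $(p|w^a)^W_q>C_2$ for at most one $a$. A remaining value of $a$ gives $d_W(p,q)\le2C_2+M_1/2$.
\end{proof}

\section{Complexes of regions}\label{sec:complex}

We now turn Theorem \ref{trees} into a statement about subgroups. Passing to a subgroup of finite index changes neither the coarse geometry of $N$ nor, by Lemma \ref{active}, its active regions. From now on we assume that $N$ acts trivially on $H_1(\Sigma;\ZZ/3)$.

The elements of $N$ are then pure in the sense of Ivanov \cite{Iv92}. If a power of $f\in N$ fixes a curve, then so does $f$. If $f$ preserves a multicurve, then it preserves each of its curves and each complementary piece. Its restriction to each piece is trivial or of infinite order.

\subsection{Parabolic subgroups}

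For subsets $X,Y$ of a group, write $X\prec Y$ if $X\subset YE$ for a finite set $E$. Write $X\sim Y$ if also $Y\prec X$. We use two standard facts about subgroups $A$ and $B$. If $A\prec B$, then $A\cap B$ has finite index in $A$. If $X\prec A$ and $X\prec B$, then $X\prec A\cap B$.

For a set $Z$ of curves, let $N^Z$ be the group of elements of $N$ that fix every curve in $Z$. We call such subgroups \emph{parabolic}. For a region $R$ we write $N^R$ when $Z$ is the set of curves of $R$. This group commutes with $N_R$. For a multicurve $\sigma$, let $D_\sigma$ be the group of multitwists about $\sigma$ that lie in $N$.

Let $P$ be parabolic. Among the curves fixed by $P$, those disjoint from all the others form a multicurve $\partial P$. In each complementary region of $\partial P$, either every curve is fixed by $P$ or none is. We call the regions of the second kind the \emph{components} of $P$. Purity gives the following properties.
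\begin{enumerate}
\item[(P1)] Each component $W$ is active and satisfies $N_W\le P$. If there are no components, then $P=D_{\partial P}$. So $P$ is finitely generated abelian or contains a non-abelian free group.
\item[(P2)] The normaliser of $P$ in $N$ is $\Norm(P)=N^{\partial P}$.
\item[(P3)] Chains of parabolic subgroups have bounded length, because $N^Z$ depends only on the subsurface filled by $Z$.
\item[(P4)] If a subgroup $A$ of $N$ satisfies $A\prec P$, then $A\le P$.
\end{enumerate}

\subsection{Uniform families}

Let $N'$ be a second normal subgroup as above, possibly for another surface. A family of coarse embeddings $N\to N'$ is \emph{uniform} if
\begin{enumerate}
\item every member sends the identity to the identity,
\item the fibres have uniformly bounded size, and
\item for each $s\in N$, the expression $\phi(x)^{-1}\phi(xs)$ takes finitely many values as both $\phi$ and $x$ vary.
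\end{enumerate}
For any coarse embedding $\phi$, the \emph{translates} $\phi_x(y)=\phi(x)^{-1}\phi(xy)$ form a uniform family.

\begin{prop}\label{centralisers}
Suppose that $N$ and $N'$ have the same rank $k\ge2$. Let $R_1,\dots,R_k$ be pairwise disjoint active regions for $N$. For each $\phi$ in a uniform family there are pairwise disjoint active regions $V_1,\dots,V_k$ for $N'$ with
\[
\phi(N^{R_i})\prec(N')^{V_i}.
\]
The $V_i$ can be chosen from a finite set that does not depend on $\phi$.
\end{prop}

\begin{proof}
Choose free groups $F_i\le N_{R_i}$ as in Lemma \ref{active}. They generate their direct product, which we identify with $T^k$. There is a finite set $E\subset N'$ such that all the maps $a\mapsto\phi(xa)$ are $E$-regular. Let $C$ be the constant of Theorem \ref{trees} for $N'$ and $E$.

Let $x\in N$, $f\in F_i$ and $h\in N^{R_i}$. Put $\beta_0(a)=\phi(xa)$ and $\beta_i(a)=\phi(xha)$, and put $\beta_j(a)=\phi(xfa)$ for the other indices $j$. Since $h$ commutes with $F_i$ and $f$ commutes with $F_j$, Theorem \ref{trees} applies. For every active $W$ it gives
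\begin{equation}\label{corner}
\min\big\{d_W(\phi(x),\phi(xf)),\ d_W(\phi(x),\phi(xh))\big\}\le C.
\end{equation}

Fix $K$ large in terms of $C$. The sphere of radius $r$ in $F_i$ has at least $3^r$ elements. By Proposition \ref{growth} and \eqref{df}, for a large $r$ independent of $\phi$, this sphere contains an element $f_i$ with $d_{V_i}(1,\phi(f_i))\ge K$ for some active $V_i$. As $\phi(f_i)\in E^r$, property (S2) leaves finitely many possibilities for $V_i$. Applying \eqref{corner} with $(x,f)=(1,f_i)$ and $(x,f)=(f_i,f_i^{-1})$ gives
\begin{equation}\label{parallel}
d_{V_i}(1,\phi(h))\le C\quad\text{and}\quad d_{V_i}(\phi(f_i),\phi(hf_i))\le C\qquad\text{for all }h\in N^{R_i}.
\end{equation}
Taking $h=f_j$ shows that $V_i$ separates $\{1,\phi(f_j)\}$ from $\{\phi(f_i),\phi(f_if_j)\}$. The same holds with $i$ and $j$ exchanged. So the $V_i$ are pairwise disjoint by Lemma \ref{block}(2).

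Now fix $i$ and omit it from the notation. By \eqref{parallel}, we have $d_V(\phi(h),\phi(hf))\ge K-2C$ for all $h\in N^R$. The element $\phi(h)^{-1}\phi(hf)$ takes finitely many values. By (S2), so does the region $\phi(h)^{-1}V$. Partition $N^R$ into finitely many classes on which both are constant.

If $h$ and $h_0$ are in the same class, then $u=\phi(h)\phi(h_0)^{-1}$ preserves $V$. It sends $\phi(h_0)$ to $\phi(h)$ and $\phi(h_0f)$ to $\phi(hf)$. By \eqref{parallel}, it moves two distant points of $\vC(V)$ by at most $2C$. The mapping class group of $V$ acts acylindrically on $\vC(V)$ \cite{Bow08}. If $K$ was chosen large enough, there are thus finitely many possibilities for the action of $u$ on $\vC(V)$. So $\phi(h)$ lies in finitely many right cosets of $(N')^V$.
\end{proof}

For a coarse embedding $\phi:N\to N'$ and a subgroup $A\le N$, let $\phi_*A$ be the smallest parabolic subgroup $P$ of $N'$ with $\phi(A)\prec P$. It exists by (P3) and depends only on the closeness class of $\phi$. Since $xA\sim xAx^{-1}$, we have
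\begin{equation}\label{translate}
(\phi_x)_*A=\phi(x)^{-1}\,\phi_*(xAx^{-1})\,\phi(x).
\end{equation}

\begin{lem}\label{normaliser}
If $(\phi_x)_*A$ takes finitely many values as $x$ varies, then $\phi(\Norm(A))\prec\Norm(\phi_*A)$.
\end{lem}

\begin{proof}
If $x,y\in\Norm(A)$ give the same value, then $\phi(y)\phi(x)^{-1}$ normalises $\phi_*A$ by \eqref{translate}.
\end{proof}

\subsection{An action on a complex of regions}

Assume that $k\ge2$. Call a region \emph{regular} if it belongs to a family of $k$ pairwise disjoint active regions. Let $\vM$ be the set of maximal elements among the groups $N^R$ with $R$ regular. Let $\vR$ be the smallest family of subgroups that contains $\vM$ and is closed under intersections and normalisers. Its members are parabolic, and it is invariant under conjugation by $G$. By (P3), every intersection reduces to a finite one.

\begin{prop}\label{lattice}
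Let $P\in\vR$ and let $\phi:N\to N$ be a coarse equivalence. Then $\phi_*P\in\vR$ and $\phi(P)\sim\phi_*P$. The group $\phi_*P$ takes finitely many values as $\phi$ ranges over a uniform family of coarse equivalences. The resulting action of $\QI(N)$ on $\vR$ preserves inclusions and normalisers, and it preserves the set of abelian members.
\end{prop}

\begin{proof}
We may assume that $\phi(1)=1$. Let $\psi$ be a coarse inverse, and suppose first that $P\in\vM$. Proposition \ref{centralisers} gives a regular region $V$ and groups $P',P''\in\vM$ with
\[
\phi(P)\prec N^V\le P',\qquad\psi(P')\prec P''.
\]
Then $P\prec P''$, so $P=P''$ by (P4) and maximality. Hence $P'\prec\phi(P)$, and $\phi(P)\sim N^V=P'=\phi_*P$. The finiteness statement follows from the corresponding statement for $V$.

These conclusions pass to intersections, with $\phi_*(P_1\cap P_2)=\phi_*P_1\cap\phi_*P_2$. Applying Lemma \ref{normaliser} to $\phi$ and to $\psi$ shows that they pass to normalisers, with $\phi_*\Norm(P)=\Norm(\phi_*P)$. By induction on the number of operations they hold on $\vR$. Finally, a non-abelian free group does not coarsely embed in a finitely generated abelian group, by comparison of growth. The last statement therefore follows from (P1).
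\end{proof}

An \emph{atom} is a minimal non-abelian member of $\vR$. Join two distinct atoms by an edge if each normalises the other, and discard the isolated atoms. We call the resulting graph $\vC_N(\Sigma)$. By Proposition \ref{lattice}, the group $\QI(N)$ acts on it.

\begin{lem}\label{atoms}
Every vertex of $\vC_N(\Sigma)$ equals $N_W$ for an active region $W$. Two atoms of this form are adjacent if and only if their regions are disjoint.
\end{lem}

\begin{proof}
Let $W$ be a component of an atom $P$. By minimality, $P$ is the intersection of all members of $\vR$ that contain $N_W$. So $W$ determines $P$, and the stabiliser of $W$ in $G$ preserves $\partial P$. Every curve outside $\partial W$ has an infinite orbit under this stabiliser. Hence $\partial P=\partial W$. It follows that either $W$ is the only component and $P=N_W$, or the components are $W$ and its complement.

Let $W'$ be a component of an atom adjacent to $P$. By (P2), $N_W$ fixes $\partial W'$ and $N_{W'}$ fixes $\partial W$. So neither boundary cuts the other region. As $W\ne W'$, the two regions are disjoint. In particular, atoms with two components are isolated. Conversely, if $W$ and $W'$ are disjoint then $N_W$ and $N_{W'}$ commute.
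\end{proof}

From now on we regard the vertices of $\vC_N(\Sigma)$ as regions.

\section{Coarsely rigid normal subgroups}\label{sec:rigid}

In this section $N$ is normal in $\Mode(\Sigma)$. We find vertices of $\vC_N(\Sigma)$ inside small blocks and then prove Theorem \ref{rigid}.

\subsection{Visible blocks}

Call a set $\vQ$ of one-boundary regions a \emph{small family} if it is nonempty and $G$-invariant, and each $Q\in\vQ$ satisfies \eqref{s1} and \eqref{s2} for some $Q_1,Q_2\in\vQ$. Two one-boundary regions are \emph{adjacent} if they are disjoint and not complementary.

\begin{lem}\label{connected}
The adjacency graph of a small family is connected.
\end{lem}

\begin{proof}
Call $Q$ \emph{narrow} if $2g(Q)<g$ and $2n(Q)<n$, dropping the first condition when $g=0$ and the second when $n=0$. Any three regions satisfying \eqref{s1} and \eqref{s2} have pairwise adjacent translates, and one of the three is narrow. Any two narrow regions have adjacent translates. So it is enough to connect the translates of one narrow region $Q$.

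Let $Q'$ be a translate adjacent to $Q$. As in Putman's method \cite{Put}, it suffices to show that the stabilisers of $Q$ and $Q'$ generate $G$. Let $H$ be the group that they generate. If $g>0$, there is a handle outside $Q\cup Q'$. The Lickorish curves can then be chosen so that each misses $Q$ or $Q'$, and $H$ maps onto $\Mod(\Sigma_{g,0})$. If $n>0$, there is a puncture $p$ outside $Q\cup Q'$. By van Kampen's theorem, $H$ contains the point-pushing group of $p$. It also contains a half twist exchanging $p$ with any other given puncture. These elements generate the kernel of the forgetful map, so $H=G$.
\end{proof}

Call a block $Q$ \emph{visible} if $N_Q\in\vR$. A visible block contains the region of an atom.

\begin{lem}\label{visible}
Suppose that $N$ has a small block. Then some minimal block is visible, and every block adjacent to a visible block is visible.
\end{lem}

\begin{proof}
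Suppose that $P\in\vR$ contains $N_Q$ and fixes a curve of $\Sigma\setminus Q$. The translates of this curve under the stabiliser of $Q$ fill $\Sigma\setminus Q$. The corresponding conjugates of $P$ therefore intersect in $N_Q$, and $Q$ is visible. If $Q$ is adjacent to a visible block $Q'$, we may take $P=\Norm(N_{Q'})=N^{\partial Q'}$. This proves the second statement.

If $Q$ is disjoint from a regular region $R$, choose $N^{R'}\in\vM$ containing $N^R$. This group contains $N_Q$, so $R'$ is disjoint from $Q$, and we may take $P=N^{R'}$. Every block contains a minimal one. It therefore remains to find a block that is disjoint from a regular region.

Let $Q,Q_1,Q_2$ be blocks satisfying \eqref{s1} and \eqref{s2}. They have disjoint translates, so $k\ge3$. If $k=3$ they are regular and we are done. If $k\ge4$, cut $\Sigma$ into four connected pieces, each containing a regular region.

Let $Y$ be a region with connected complement and $b$ boundary components, and put $q(Y)=g(Y)+b-1$. The complement of $Y$ has genus $g-q(Y)$. Adding $b-1$ bands to $Y$ gives a one-boundary subsurface of genus $q(Y)$ with the same punctures. Suppose that two disjoint such regions $Y,Y'$ contain regular regions and satisfy $q(Y)+q(Y')\le g$. Then $Y'$ lies in a block that has a translate disjoint from $Y$, and we are done.

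If one of the four pieces has disconnected complement, then two of its complementary components form such a pair. Otherwise, counting Euler characteristics with the punctures filled in shows that the four values of $q$ have sum at most $2g+2$. If no two of them have sum at most $g$, then all four equal $(g+1)/2$. In that case some piece has a complement of genus $(g-1)/2$ with at least $n/2$ punctures. This complement contains a translate of the narrow member of $Q,Q_1,Q_2$.
\end{proof}

\subsection{Completing the proof}

We need the following case of \cite[Theorem 1.7]{BM} and \cite[Theorem 2]{McL}. Our regions are never annuli, so the condition on corks in those theorems is vacuous.

\begin{thm}[Brendle--Margalit, McLeay]\label{complex}
Let $X$ be the disjointness graph of a $\Mode(\Sigma)$-invariant set of regions. Suppose that $X$ is connected and that every complementary component of a vertex contains a vertex. Suppose also that the minimal one-boundary regions containing a vertex form a small family. Then $\Mode(\Sigma)\to\Aut X$ is an isomorphism.
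\end{thm}

\begin{prop}\label{finish}
Let $\vV$ be a $\QI(N)$-invariant set of vertices of $\vC_N(\Sigma)$. Let $\vQ$ be the set of blocks that are minimal among those containing a member of $\vV$. If $\vQ$ is a small family and $\Mode(\Sigma)\to\Comm N$ is surjective, then $N$ is coarsely rigid.
\end{prop}

\begin{proof}
By Lemma \ref{connected}, the members of $\vV$ that lie in members of $\vQ$ belong to one component $X^\sharp$ of the graph spanned by $\vV$. This component is $\Mode(\Sigma)$-invariant.

We fill holes as in \cite[Section 2]{BM}. For $W\in X^\sharp$, let $\overline W$ be the union of $W$ and those complementary components that contain no vertex of $X^\sharp$. Suppose that a vertex $W'$ lies in a complementary component $Y$ of $W$. Then $\Sigma\setminus Y$ is connected and contains a vertex, so $\overline{W'}\subset Y$. Thus filling preserves disjointness, and every complementary component of a filling contains a filling. The same reasoning shows that every member of $\vQ$ contains a filling. Hence the disjointness graph $X$ of the fillings satisfies the hypotheses of Theorem \ref{complex}.

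By invariance, the neighbours of $W$ fill the complement of $\overline W$. So two vertices have the same filling exactly when they have the same link. Every automorphism of $X^\sharp$ therefore induces one of $X$. Let $\Gamma_0$ be the stabiliser of $X^\sharp$ in $\QI(N)$. We obtain a homomorphism $\theta:\Gamma_0\to\Mode(\Sigma)$ that is left inverse to the natural map. In particular, we may regard $\Mode(\Sigma)$ as a subgroup of $\QI(N)$.

Left multiplication by $x\in N$ is close to conjugation by $x$. For any coarse equivalence $\phi$ we thus have
\begin{equation}\label{class}
[\phi_x]=\phi(x)^{-1}[\phi]\,x\quad\text{in }\QI(N).
\end{equation}
Choose a finite set $B\subset X^\sharp$ such that the boundaries of its fillings fill $\Sigma$. Only finitely many mapping classes fix all these fillings. Let $[\phi]\in\Gamma_0$. By Proposition \ref{lattice}, the translates $\phi_x$ have finitely many restrictions to $B$. So $\phi(x)^{-1}\theta([\phi])x$ takes finitely many values. This says that $\phi$ is close to conjugation by $\theta([\phi])$. Hence $\Gamma_0=\Mode(\Sigma)$.

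The pointwise stabiliser of $B$ in $\QI(N)$ lies in $\Gamma_0$, so it is finite. By Proposition \ref{lattice}, \emph{every uniform family of coarse equivalences has finite image in $\QI(N)$}.

Now let $\phi$ be any coarse equivalence. By \eqref{class} there is a finite set $S\subset\QI(N)$ such that $[\phi]x[\phi]^{-1}\in\phi(x)S$ for all $x\in N$. Thus $[\phi]N[\phi]^{-1}\sim N$, and these subgroups are commensurable. Conjugation by $[\phi]$ is then an abstract commensuration of $N$, and it is close to $\phi$ on its domain. By hypothesis it is induced by a mapping class. So $\QI(N)=\Mode(\Sigma)$.

Finally, let $\psi:\Lambda\to N$ be a coarse equivalence, with coarse inverse $\bar\psi$. For $a\in\Lambda$ put $\phi^a(x)=\psi(a\bar\psi(x))$. The map $\alpha(a)=[\phi^a]$ is a homomorphism $\Lambda\to\Mode(\Sigma)$. The maps $\phi^a(1)^{-1}\phi^a$ form a uniform family, so $\phi^a(1)^{-1}\alpha(a)$ takes finitely many values. Hence $\alpha$ is close to $\psi$. It follows that $\alpha$ has finite kernel and that $\alpha(\Lambda)\sim N$, so its image is commensurable with $N$.
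\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The minimal blocks form a small family. By Lemmas \ref{connected} and \ref{visible} they are all visible. Each is disjoint from another, so each contains a vertex of $\vC_N(\Sigma)$. The maps $\Mode(\Sigma)\to\Aut N\to\Comm N$ are isomorphisms by \cite[Theorem 1.1]{BM} and \cite[Theorem 1]{McL}. We may therefore apply Proposition \ref{finish}, with $\vV$ the set of all vertices.
\end{proof}

The next argument is a coarse version of an observation of Chen \cite[Section 1.1]{BM}.

\begin{proof}[Proof of Corollary \ref{classify}]
A coarse equivalence $N'\to N$ induces an isomorphism $\QI(N')\to\QI(N)$. By Theorem \ref{rigid} this is an automorphism of $\Mode(\Sigma)$, so it is inner \cite{Iv97,Kor}. Its restriction to $N'$ is the homomorphism $\alpha$ constructed above. Hence $N'=\alpha(N')$ is commensurable with $N$. The converse is clear.
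\end{proof}

\subsection{Application to surface braid groups}

\begin{proof}[Proof of Theorem \ref{braid}]
Consider a region with no punctures and with no boundary curve that bounds a punctured disc. Its curves remain distinct after the punctures are forgotten, so it is inactive. It follows that the minimal blocks are $\Sigma^1_{1,1}$, $\Sigma^1_{0,3}$ and $\Sigma^1_{g,0}$. The second is adjacent to translates of the other two. By Lemma \ref{visible} all three are visible.

Let $\vV$ be the set of vertices of $\vC_N(\Sigma)$ that lie in a clique of size $j=\lfloor(n+3)/2\rfloor$. This set is $\QI(N)$-invariant. Choose four disjoint copies of $\Sigma^1_{1,1}$ and a disjoint copy of $\Sigma^1_{0,3}$. Add $\lfloor(n-7)/2\rfloor$ disjoint twice-punctured annuli, each separating the first two of these blocks from the other three. Each annulus $W$ is active. It is the intersection of two blocks that are adjacent to copies of $\Sigma^1_{1,1}$, so $N_W\in\vR$. We have found $j$ disjoint regions, each containing a vertex. So $\Sigma^1_{1,1}$ and $\Sigma^1_{0,3}$ contain members of $\vV$.

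On the other hand, an active region inside $\Sigma^1_{g,0}$ must border the complementary disc. Every active region disjoint from it lies in that disc. The disc has Euler characteristic $1-n$, so it contains at most $\lfloor(n-1)/2\rfloor=j-2$ disjoint regions. Thus $\Sigma^1_{g,0}$ contains no member of $\vV$.

The family $\vQ$ of Proposition \ref{finish} therefore consists of the copies of $\Sigma^1_{1,1}$ and $\Sigma^1_{0,3}$. It is small, with $Q_1=Q_2=\Sigma^1_{1,1}$. Kida--Yamagata \cite{KY} proved that every abstract commensuration of $\mathcal B_{g,n}$ is induced by a mapping class when $g,n\ge2$. So Proposition \ref{finish} applies.
\end{proof}

\section{Coarse embeddings}\label{sec:embed}

It remains to prove Theorem \ref{embed}. A coarse embedding has no inverse, so Proposition \ref{lattice} is not available. We use instead the fact that a coarse embedding $\ZZ^a\to\ZZ^b$ forces $a\le b$, and is coarsely surjective when $a=b$ \cite{DK}.

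\subsection*{Tight multicurves}
Put $k=\lfloor(\xi+1)/2\rfloor$. A family of $l$ disjoint regions has at least $l-1$ boundary curves and contains $l$ further disjoint curves, so $l\le k$. Call a multicurve \emph{tight} if it is the boundary of $k$ disjoint regions of complexity one. The other complementary pieces are then pairs of pants, and the multicurve has $\xi-k$ curves. The boundary of any other family of $k$ disjoint regions has fewer curves.

\begin{lem}\label{tight}
Every curve $c$ lies in a pants decomposition that contains a tight multicurve.
\end{lem}

\begin{proof}
This is clear when $\xi\le2$. If $\xi\ge3$, some curve that does not cross $c$ cuts off a copy of $\Sigma^1_{1,0}$ or $\Sigma^1_{0,3}$. The other side has complexity $\xi-2$. Regard its boundary as a puncture and apply induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Let $N\le H$ be generated by the $3m$th powers of all Dehn twists. Let $N'$ be the kernel of the action of $\Mod(\Sigma')$ on $H_1(\Sigma';\ZZ/3)$. For both groups every region is active, so both have rank $k$. After replacing the given embedding by a close one, we may assume that it takes values in $N'$ and fixes the identity. Its translates by elements of $H$ restrict to a uniform family of maps $N\to N'$. Let $\phi$ be a member of this family. Each region or multicurve constructed from $\phi$ below lies in a finite set that does not depend on $\phi$, so Lemma \ref{normaliser} applies at every stage.

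Let $\sigma$ be a tight multicurve with regions $R_1,\dots,R_k$. Let $V_1,\dots,V_k$ be given by Proposition \ref{centralisers}, and let $\sigma'$ be their boundary. Then
\[
\phi(D_\sigma)\prec\bigcap_i(N')^{V_i}=D_{\sigma'}.
\]
Comparing ranks shows that $\sigma'$ is tight and that $\phi(D_\sigma)\sim D_{\sigma'}$. By Lemma \ref{normaliser}, we have $\phi(N^\sigma)\prec(N')^{\sigma'}$.

Let $e$ be a curve of $R_1$. The group $D_e$ lies in $N^\sigma$ and in $N^{R_i}$ for $i\ge2$. Hence
\[
\phi_*D_e\le P=(N')^{\sigma'}\cap\bigcap_{i\ge2}(N')^{V_i}.
\]
The only component of $P$ is $V_1$. Choose a mapping class that fixes $e$ and takes $\sigma$ to a multicurve $\tilde\sigma$ having no curve in common with $\sigma$. Repeat the construction to obtain $\tilde\sigma'$, $\tilde V_1$ and $\tilde P$. Since $D_\sigma\cap D_{\tilde\sigma}$ is trivial and $\phi$ is a coarse embedding, $\sigma'$ and $\tilde\sigma'$ have no curve in common. So $V_1$ and $\tilde V_1$ are distinct regions of complexity one, and $P\cap\tilde P$ has no components.

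It follows that $\phi_*D_e=D_\omega$ for one of finitely many multicurves $\omega$. Every curve in $\omega$ belongs to $\sigma'$ or is a curve of $V_1$. We cannot have $\omega\subset\sigma'$, since that would give $\phi(D_e)\prec\phi(D_\sigma)$ and hence $D_e\prec D_\sigma$. So $\omega$ contains a curve $e'$ of $V_1$. By Lemma \ref{normaliser}, we have $\phi(N^e)\prec(N')^{e'}$. The same argument applies in each $R_i$.

Let $\pi=\sigma\cup\{e_1,\dots,e_k\}$ be a pants decomposition. Then $\pi'=\sigma'\cup\{e_1',\dots,e_k'\}$ is also a pants decomposition, and $\phi(D_\pi)\prec(N')^{\pi'}=D_{\pi'}$. The ranks agree, so $\phi(D_\pi)\sim D_{\pi'}$.

By Lemma \ref{tight}, every curve $c$ lies in such a pants decomposition. It is the only common curve of this decomposition and a suitable translate. Intersecting the two twist groups shows that $\phi(D_c)\sim D_{\Phi(c)}$ for a single curve $\Phi(c)$. The map $\Phi$ is injective because $\phi$ is a coarse embedding. By Lemma \ref{normaliser} we have $\phi(N^c)\prec(N')^{\Phi(c)}$, so $\Phi$ preserves disjointness.

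Shackleton \cite{Sha} proved that an injective simplicial map between curve complexes of the same complexity $\xi\ge4$ is induced by a homeomorphism. Take $\phi$ now to be the original embedding, and let $\theta:\Sigma\to\Sigma'$ induce $\Phi$. The computation in \eqref{translate} shows that, for $x\in H$, the map on curves given by $\phi_x$ is $\phi(x)^{-1}\theta x$. These maps send each curve into a finite set. Applying this to a finite filling set of curves shows that $\phi(x)^{-1}\theta x$ takes finitely many values. Hence $\phi$ is close to $x\mapsto\theta x\theta^{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Beh} J. Behrstock. Asymptotic geometry of the mapping class group and Teichm\"uller space. \emph{Geom. Topol.} 10, 2006.

\bibitem{BH S}\label{bhs-placeholder}\end{thebibliography}
\end{document}
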